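# Size of the free boundary in nonlocal obstacle problems and in the Signorini problem of elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a stable operator of order $2s$ in $\mathbb R^n$ whose kernel has an entire angular density, and let $u$ solve the obstacle problem for $L$ with a real analytic obstacle. We show that the *whole free boundary*, degenerate points included, has Minkowski dimension at most $n-\epsilon$ on compact sets, where $\epsilon>0$ depends only on $L$. Free boundaries also have measure zero for a Baire generic smooth density, but not for every smooth density.

The same method gives the sharp bound $d-2$ for the dimension of the free boundary in the *Signorini problem* for an isotropic elastic body in $\mathbb R^d$ with curved analytic boundary. For both problems we obtain a *doubling inequality* and *strong unique continuation*.

## 1. Introduction

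This paper concerns the size of the free boundary in two obstacle problems for which no monotonicity formula is known. For the first one, let $n\ge2$, $s\in(0,1)$ and
$$Lu(x)=\mathrm{p.v.}\int_{\mathbb R^n}\big(u(x)-u(x+y)\big)\frac{a(y/|y|)}{|y|^{n+2s}}\,dy+b\cdot\nabla u(x).\tag{1.1}$$
The *density* $a$ is a positive, even, smooth function on $\mathbb S^{n-1}$. The drift $b\in\mathbb R^n$ is zero if $s<1/2$.

Given an open set $\Omega\subset\mathbb R^n$ and an obstacle $\varphi$, we consider functions $u\in L^1(\mathbb R^n,(1+|x|)^{-n-2s}dx)$ that are continuous in $\Omega$ and satisfy
$$u\ge\varphi\ \text{ and }\ Lu\ge0\ \text{ in }\Omega,\qquad Lu=0\ \text{ in }\Omega\cap\{u>\varphi\},\tag{1.2}$$
in the sense of distributions. The *free boundary* is $\Gamma=\Omega\cap\partial\{u>\varphi\}$. If $a=\sum_\ell a_\ell$ is the expansion in spherical harmonics, we set
$$\|a\|_*=\sum_{\ell\ge0}5^\ell\|a_\ell\|_\infty .$$

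**Theorem 1.1.** *Let $L$ be as in (1.1), with $\|a\|_*<\infty$. There exists $\epsilon_1=\epsilon_1(L)>0$ such that, for every solution of (1.2) with $\varphi$ real analytic in $\Omega$,*
$$\dim_{\overline{\mathcal M}}(\Gamma\cap F)\le n-\epsilon_1\qquad\text{for every compact }F\subset\Omega.$$

Here $\dim_{\overline{\mathcal M}}$ is the upper Minkowski dimension.

**Remark 1.2.**

- The condition $\|a\|_*<\infty$ holds whenever $a$ is the restriction of an entire function, for instance a polynomial (see (6.1)). No closeness to the fractional Laplacian is required.
- The theorem covers the operator $\sqrt{-\Delta}+b\cdot\nabla$ with critical drift, studied in [FR1].
- Analyticity of $\varphi$ cannot be replaced by smoothness, even for the fractional Laplacian [FR2].

For densities that are only smooth, the answer depends on the density.

**Theorem 1.3.** *Fix $n$ and $s$, and let $b=0$.*

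1. *There is a dense $G_\delta$ set of densities, in the $C^\infty$ topology, for which every solution of (1.2) with analytic obstacle has $|\Gamma|=0$.*
2. *There are densities, arbitrarily close to a constant in $C^\infty$, for which some solution of (1.2) with analytic obstacle has $|\Gamma|>0$.*

The second problem is the frictionless contact of an elastic body $\Omega\subset\mathbb R^d$ with a rigid support. Let $\Sigma\subset\partial\Omega$ be a relatively open real analytic hypersurface, with $\Omega$ on one side and outer unit normal $\nu$. Let
$$\sigma(U)=\lambda(\operatorname{div}U)I+\mu(\nabla U+\nabla U^T),\qquad \mu>0,\quad d\lambda+2\mu>0.$$
The displacement $U\in H^1(\Omega)\cap C(\Omega\cup\Sigma)$ and the contact pressure $g$ satisfy
$$\begin{cases}\operatorname{div}\sigma(U)+f=0&\text{in }\Omega,\\ \sigma(U)\nu=-g\nu,\quad g\ge0,\quad U\cdot\nu\le\varphi&\text{on }\Sigma,\\ g=0&\text{on }\Sigma\cap\{U\cdot\nu<\varphi\}.\end{cases}\tag{1.3}$$
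Variational solutions are continuous up to $\Sigma$ by [Sc]. Now $\Gamma$ denotes the boundary in $\Sigma$ of the contact set $\{U\cdot\nu=\varphi\}$.

**Theorem 1.4.** *Let $d\ge3$ and let $U$ solve (1.3), with $f$ analytic near $\Sigma$ and $\varphi$ analytic on $\Sigma$. Then*
$$\dim_{\overline{\mathcal M}}(\Gamma\cap F)\le d-2\qquad\text{for every compact }F\subset\Sigma.$$

The bound is attained as soon as the contact set and its complement both have interior points in one component of $\Sigma$.

We now describe what was known. For the fractional Laplacian, the extension problem makes Almgren's frequency function available. This led to the optimal regularity of solutions and the regularity of the free boundary near regular points [CSS], and to the description of singular points [GP]. M. Focardi and E. Spadaro [FS1, FS2] used it to prove that, for analytic obstacles, the whole free boundary has locally finite $(n-1)$-dimensional Minkowski content. L. Ferreri, L. Spolaor and B. Velichkov [FSV] obtained the corresponding dimension bound for a class of scalar quasilinear thin obstacle problems, again through Almgren's frequency.

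For general stable operators, L. Caffarelli, X. Ros-Oton and J. Serra [CRS] showed that $\Gamma$ splits into a $C^{1,\alpha}$ regular part and a set of *degenerate points*. Understanding the degenerate points is a central open problem of the theory (see [FR3, Chapter 4]). To our knowledge, it was not known that they form a null set for analytic obstacles, unless the operator is the fractional Laplacian up to a linear change of variables.

For problem (1.3), D. Kinderlehrer [Ki] studied the contact set in the plane. R. Schumann [Sc] proved $C^{1,\alpha}$ regularity in all dimensions by passing to a scalar pseudodifferential inequality on the boundary. For flat $\Sigma$, J. Andersson [An] proved optimal regularity, and A. Rüland and W. Shi [RS] reduced the problem to the obstacle problem for $\sqrt{-\Delta}$. For curved $\Sigma$, the boundary operator has nonlocal lower order terms. These do not inherit the vanishing of the solution at a point, so they cannot be treated as errors in Almgren's formula.

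The scheme of our proof comes from J. M. Gallegos [Ga], who built on [Lo, To, LMNN]. He bounded the Minkowski dimension of the set of boundary points near which a solution of an elliptic equation changes sign, in a setting without monotonicity at those points. His argument combines two statements on a tree of cubes:

- a cube of large frequency has descendants of half that frequency;
- a cube of bounded frequency has descendants that miss the bad set.

Lemmas 4.1 and 5.1 are our versions of these statements.

The new ingredient is a frequency function for which they can be proved. We build it from the sign of $u-\varphi$. Let $K$ be the kernel of $L$. If $\Delta^kK>0$, then one derivative of order $2k$ of the equation controls a moment of $u-\varphi$ with a very singular weight. This gives a three ball inequality (Proposition 3.2). The idea of reading moments of a nonnegative function from Taylor coefficients appears in the local Hopf lemma of M. S. Baouendi and L. P. Rothschild [BR], extended to analytic elliptic equations by S. Berhanu [Be]. We show that $\Delta^kK>0$ for large $k$ in both of our problems.

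The three ball inequality also has the following consequence. Write $w=u-\varphi$ and $g=Lu$ in the setting of Theorem 1.1. Write $w=\varphi-U\cdot\nu$ and $s=1/2$ in that of Theorem 1.4, where balls are taken in $\Sigma$.

**Corollary 1.5.** *In either setting, every point of $\Gamma$ has a neighborhood in which*
$$\int_{B(x,2r)}(w+r^{2s}g)\le C\int_{B(x,r)}(w+r^{2s}g)$$
*for all $x$ and all small $r$, with $C$ depending on the solution. If $w$ and $g$ both vanish to infinite order at a point, in the $L^1$ sense, then they vanish on the component of $\Omega$ (respectively $\Sigma$) containing that point.*

**Further questions.** Theorem 1.4 is sharp, but for stable operators our results leave the following open.

- Can one take $\epsilon_1=1$ in Theorem 1.1?
- Does Theorem 1.1 hold for every real analytic density? Our hypothesis requires a definite radius of analyticity.

**Outline of the paper.** Section 2 introduces a class of operators that covers both problems. The frequency function is constructed in Section 3, and the two main lemmas are proved in Sections 4 and 5. Theorems 1.1 and 1.4 are proved in Sections 6 and 7, and Theorem 1.3 in Sections 8 and 9. Appendix A shows that the boundary operator of elasticity belongs to our class.

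## 2. Admissible operators and some properties of solutions

**Notation:** $tB$ is the ball concentric with $B$ and with $t$ times its radius, and $|\nabla^jv|=\max_{|\alpha|=j}|\partial^\alpha v|$. In Sections 2–5, the constants $C$ and $c$ depend only on the operator. They never depend on the integer $k$.

Let $B_0\subset\mathbb R^n$ be a ball of radius at most $1/2$. Let $L$ be a real, uniformly elliptic pseudodifferential operator with symbol in $S^{2s}_{1,0}(\mathbb R^n\times\mathbb R^n)$. We write $-K(x,y)$ for its Schwartz kernel off the diagonal.

**Definition 2.1.** The operator $L$ is *admissible* in $B_0$ if there are $\Lambda\ge1$ and $k_0\ge1$ such that, for $x\ne y$ in $B_0$,

- (K1) $K(x,y)\ge0$;
- (K2) $|\nabla_x^jK(x,y)|\le\Lambda^{j+1}j!\,|x-y|^{-n-2s-j}$ for all $j\ge0$;
- (K3) $\Delta_x^kK(x,y)\ge\Lambda^{-2k}(2k)!\,|x-y|^{-n-2s-2k}$ for all $k\ge k_0$.

We study functions $w\in C(\overline{B_0})$, extended by zero, such that
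$$w\ge0,\qquad g:=Lw+\psi\ge0\ \text{ in }B_0,\qquad g=0\ \text{ in }B_0\cap\{w>0\}.\tag{2.1}$$
We set $\Gamma=B_0\cap\partial\{w>0\}$. Unless we say otherwise, $L$ is admissible and $\psi$ is analytic in $B_0$. By ellipticity, $w$ is smooth in $B_0\cap\{w>0\}$.

All balls $B$ below satisfy $2\overline B\subset B_0$. We define
$$w_B=w\mathbf 1_B,\qquad \psi_B(z)=\psi(z)-\int_{B_0\setminus B}K(z,y)w(y)\,dy\quad(z\in B).$$
Then $g=Lw_B+\psi_B$ in $B$. For $B'\subset B$ we have
$$\psi_{B'}=\psi_B-\int_{B\setminus B'}K(\cdot,y)w(y)\,dy\quad\text{in }B'.\tag{2.2}$$

### 2.1. Standard estimates

Summing over Littlewood–Paley pieces gives, for $0<r\le1$,
$$\|L\phi\|_\infty+\|L^*\phi\|_\infty\le Cr^{-2s}\big(\|\phi\|_\infty+r^2\|\nabla^2\phi\|_\infty\big).\tag{2.3}$$

We also use interior regularity in scaled form. If $v\in L^1$ vanishes outside a ball $B$ of radius $r$, then
$$\|v\|_{L^\infty(\frac14B)}+r^s[v]_{C^s(\frac14B)}\le C\big(r^{-n}\|v\|_{L^1}+r^{2s}\|Lv\|_{L^\infty(\frac12B)}\big).\tag{2.4}$$
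To see the scaling, bound the frequencies of $v$ below $1/r$ by $\|v\|_{L^1}$, and recover the others from $Lv$ with a parametrix. The part of $Lv$ cut off inside $\frac12B$ gives the second term. The remaining part is paired with a kernel that is smooth at scale $r$ and of size $r^{2s-n}$, so (2.3) for $L^*$ bounds it by the first term.

Finally, suppose that $\phi\ge0$ is bounded, vanishes outside $B_0$, and is smooth near $z\in B_0$. Then
$$\phi(z)=0\quad\Longrightarrow\quad L\phi(z)=-\int K(z,y)\phi(y)\,dy\le0.\tag{2.5}$$
Indeed, by (2.3), the part of $\phi$ cut off at distance $\epsilon$ from $z$ contributes $O(\epsilon^{2-2s})$.

### 2.2. Two consequences of the maximum principle

The first is the Lewy–Stampacchia inequality.

**Lemma 2.2.** *In every ball $B$ we have $0\le g\le\psi_B\mathbf 1_{\{w=0\}}$. In particular, $g$ is a locally bounded function and $|Lw_B|\le|\psi_B|$ in $B$.*

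*Proof.* Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,\epsilon]$ and $\beta'=1$ on $[2\epsilon,\infty)$. Then $\beta(w_B)$ is smooth in $B$. For $z\in B$, apply (2.5) to
$$\phi=\beta(w_B)-\beta(w(z))\mathbf 1_B-\beta'(w(z))\big(w_B-w(z)\mathbf 1_B\big).$$
Since $Lw_B=-\psi_B$ where $w>0$, we get
$$L\beta(w_B)\le-\beta'(w)\psi_B+\big(\beta(w)-w\beta'(w)\big)L\mathbf 1_B\quad\text{in }B.$$
Letting $\epsilon\to0$ gives $Lw_B\le-\psi_B\mathbf 1_{\{w>0\}}$ as distributions, which is the claim. ∎

**Lemma 2.3.** *There is $c>0$ with the following property. If $B$ has radius $r$, $\psi_B\ge m>0$ in $\frac12B$, and $w\le c\,m\,r^{2s}$ in $B$, then $w=0$ in $\frac14B$.*

*Proof.* Take nonnegative cutoffs $\chi_1,\chi_2\in C_c^\infty(2B)$ at scale $r$, with $\chi_1=0$ in $\frac14B$, $\chi_1=1$ in $B\setminus\frac12B$, and $\chi_2=1$ in $B$. Let $M=\sup_Bw$ and $t=\sup(w_B-M\chi_1)\le M$.

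If $t>0$, the supremum is attained at some $z\in\frac12B$ with $w(z)>0$. Applying (2.5) to $M\chi_1+t\chi_2-w_B$ gives
$$m\le\psi_B(z)\le-ML\chi_1(z)-tL\chi_2(z)\le CMr^{-2s}.$$
This is impossible for small $c$. Hence $w_B\le M\chi_1$. ∎

## 3. Frequency function for solutions of nonlocal obstacle problems

For $B=B(x,r)$ we define
$$E(x,r)=r^{-n}\int_B(r^{-2s}w+g),$$
$$H(x,r)=r^{-n-2s}\int_Bw+\sup_{j\ge0}\ \frac1{j!}\Big(\frac r{2\Lambda}\Big)^j\sup_{\frac12B}|\nabla^j\psi_B|.$$
Thus $E$ measures the solution inside $B$, while $H$ also measures the influence of the exterior. By (K2) and the analyticity of $\psi$, $H(x,r)$ is finite for small $r$, locally uniformly in $x$. We write $H_1$ for the same expression with the supremum restricted to $j\le1$.

**Lemma 3.1.** *We have $E(x,r/2)\le CH(x,r)$. If $B(x',r')\subset B(x,r)$ and $B(x',r'/2)\subset B(x,r/2)$, then*
$$H(x',r')\le C(r/r')^{n+2s}H(x,r),$$
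*and the same holds for $H_1$.*

*Proof.* The first claim follows from Lemma 2.2. The second follows from (2.2) and (K2), because $|z-y|\ge r'/2$ for $z\in B(x',r'/2)$ and $y\notin B(x',r')$. ∎

### 3.1. The three ball inequality

**Proposition 3.2.** *There is $C_1\ge1$ such that, for all $k\ge k_0$ and $0<\rho\le r\le R$,*
$$H(x,r)\le C_1^k\Big[\Big(\frac r\rho\Big)^{2k}E(x,\rho)+\Big(\frac rR\Big)^{2k}H(x,R)\Big].\tag{3.1}$$

*Proof.* Take $x=0$, and write $B_t=B(0,t)$ and $\psi_t=\psi_{B_t}$ for $t>0$. Set
$$S=\rho^{-2k}E(0,\rho)+R^{-2k}H(0,R).$$
We must show that $H(0,r)\le C^kr^{2k}S$. From $\psi_\rho=g-Lw_{B_\rho}$ and (2.3) we get
$$\Big|\int\psi_\rho\phi\Big|\le C\rho^nE(0,\rho)\big(\|\phi\|_\infty+\rho^2\|\nabla^2\phi\|_\infty\big),\qquad\phi\in C_c^\infty(B_\rho).\tag{3.2}$$

*Step 1: a moment of $w$.* Let $\zeta$ be the convolution of $2k+3$ copies of a standard mollifier of radius $\rho/(4k+8)$. Then $\zeta\ge0$ has integral one and is supported in $B_{\rho/2}$. Moreover, $|\nabla^j\zeta|\le(Ck/\rho)^{n+j}$ for $j\le2k+2$. Using (3.2) with $\phi=\Delta^k\zeta$, and the definition of $H(0,R)$, we find
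$$\Big|\int\zeta\,\Delta^k\psi_\rho\Big|+\Big|\int\zeta\,\Delta^k\psi_R\Big|\le C^k(2k)!\,S.$$
On the other hand, (2.2) gives
$$\int\zeta\,\Delta^k(\psi_R-\psi_\rho)=\int_{B_R\setminus B_\rho}\int\zeta(z)\,\Delta_z^kK(z,y)\,dz\ w(y)\,dy.\tag{3.3}$$
Here $|z-y|\le2|y|$. Since $w\ge0$, condition (K3) implies
$$\int_{B_R\setminus B_\rho}\frac{w(y)}{|y|^{n+2s+2k}}\,dy\le C^kS.\tag{3.4}$$
In particular, $r^{-n-2s}\int_{B_r}w\le C^kr^{2k}S$.

*Step 2: derivatives of order $j\ge2k$.* Let $\rho\le t\le R$. For $z\in B_{t/2}$ and $|y|\ge t$ we have $|z-y|\ge|y|/2$. By (2.2), (K2) and (3.4),
$$\frac1{j!}\Big(\frac t{2\Lambda}\Big)^j|\nabla^j\psi_t(z)|\le\Big(\frac tR\Big)^jH(0,R)+C\int_{B_R\setminus B_t}\Big(\frac t{|y|}\Big)^j\frac{w(y)\,dy}{|y|^{n+2s}}\le C^kt^{2k}S.\tag{3.5}$$

*Step 3: derivatives of order $j<2k$.* Let $P$ be the Taylor polynomial of degree $2k-1$ of $\psi_\rho(\rho\,\cdot)$ at $0$. By (3.5) with $t=\rho$ and $j=2k$,
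$$|\psi_\rho(\rho\,\cdot)-P|\le C^k\rho^{2k}S\quad\text{in }B_{1/2}.$$
On polynomials of degree less than $2k$, the $L^2(B_{1/4})$ norm, the $C^2(B_1)$ norm and the largest coefficient are comparable with constants $C^k$. This follows by expanding in Legendre polynomials on a cube.

Fix a nonnegative $\chi\in C_c^\infty(B_{1/2})$ that equals one on $B_{1/4}$. Applying (3.2) to $(\chi P)(\cdot/\rho)$, we obtain
$$\int\chi P^2\le C^k\rho^{2k}S\,\|P\|_{C^2(B_1)}.$$
Hence the coefficients of $P$ are at most $C^k\rho^{2k}S$. Now (2.2), (K2) and (3.4) give, for $j<2k$,
$$\frac{r^j}{j!}|\nabla^j\psi_r(0)|\le C^k\Big(\frac r\rho\Big)^j\rho^{2k}S+C^k\int_{B_r\setminus B_\rho}\Big(\frac r{|y|}\Big)^j\frac{w(y)\,dy}{|y|^{n+2s}}\le C^kr^{2k}S.$$
Finally, expand $\nabla^j\psi_r$ at $0$, and bound the remainder by (3.5) with $t=r$ at order $2k$. The combinatorial factors are at most $\binom ijn^i\le C^k$, where $j\le i\le 2k$. So the last estimate holds throughout $B_{r/2}$, with a larger $C$.

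Together with Steps 1 and 2, this bounds every term in $H(0,r)$. ∎

### 3.2. The frequency function

Fix $\theta\in(0,1/32]$ such that $C_1(8\theta)^2\le1/e$.

**Definition 3.3.** The *frequency* of the ball $B(x,r)$ is
$$N(x,r)=\max\Big\{2,\ \log\frac{H(x,r)}{E(x,\theta r)}\Big\},$$
with $N(x,r)=\infty$ if $E(x,\theta r)=0$.

The next lemma uses the absorption argument by which Donnelly and Fefferman [DF] derived doubling from a Carleman estimate.

**Lemma 3.4.** *There is $C_2$ with the following property. Let $N=N(x_0,R)<\infty$ and $|x-x_0|\le\theta R$. Then, for $0<r\le4\theta R$,*
$$N(x,r)\le C_2N\qquad\text{and}\qquad E(x,r)\ge(r/R)^{C_2N}H(x,R/2)>0.$$

*Proof.* By Lemma 3.1,
$$H(x,R/2)\le CH(x_0,R)\le Ce^NE(x_0,\theta R)\le C'e^NH(x,4\theta R).$$
The same lemma shows that $H(x,R/2)>0$, since $H(x,4\theta R)>0$. Let $k\ge k_0$ be the least integer with $C'e^{N-k}\le1/2$, so that $k\le CN$.

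Apply (3.1) with radii $\rho\le4\theta R\le R/2$. By the choice of $\theta$ and $k$, the second term on the right is at most half of the left side. It is therefore at most the first term, that is,
$$(R/2)^{-2k}H(x,R/2)\le\rho^{-2k}E(x,\rho)\qquad(0<\rho\le4\theta R).$$
This is the second claim. Inserting it in (3.1) with radii $\theta r\le r\le R/2$ gives
$$H(x,r)\le2C_1^k\theta^{-2k}E(x,\theta r),$$
which is the first claim. ∎

## 4. Behavior of the frequency function on cubes

For a closed cube $Q$ with center $x_Q$ and side $\ell(Q)$, let
$$N^*(Q)=\sup\{N(x,r):x\in Q,\ 0<r\le\ell(Q)\}.$$
This quantity does not increase when we pass to a subcube. We write $\mathcal D^J(Q)$ for the family of $2^{nJ}$ dyadic subcubes of $Q$ of side $2^{-J}\ell(Q)$.

If $x_0\in\Gamma$ and $R$ is small, then $H(x_0,R)<\infty$ and $E(x_0,\theta R)>0$. Lemma 3.4 then shows that
$$\text{every }x_0\in\Gamma\text{ is the center of a cube }Q_0\text{ with }N^*(Q_0)<\infty.\tag{4.1}$$

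**Lemma 4.1.** *There are $N_0\ge2$ and $J_1$, depending only on $L$, with the following property. If $N_0<N^*(Q)<\infty$ and $J\ge J_1$, then some $Q'\in\mathcal D^J(Q)$ satisfies $N^*(Q')\le N^*(Q)/2$.*

*Proof.* Let $N=N^*(Q)$ and $R=\ell(Q)$. For a small $t<1/C_1$, set $r=tR/2$ and $\rho=\theta r$.

The ball $B(x_Q,\theta R)$ is covered by at most $(3\theta R/\rho)^n$ balls of radius $\rho$ centered in it. One of them, $B(x,\rho)$, satisfies
$$E(x,\rho)\ge3^{-n}E(x_Q,\theta R)\ge ce^{-N}H(x,R/2),$$
where we used Lemma 3.1. Take $k=k_0+\lceil N/\log(1/t)\rceil$, so that $(C_1t^2)^k\le e^{-N}$. By (3.1),
$$H(x,r)\le C_1^k\theta^{-2k}E(x,\rho)+e^{-N}H(x,R/2)\le C^kE(x,\rho).$$
Hence $N(x,r)\le Ck$.

Let $Q'$ be a dyadic subcube of $Q$ that contains $x$ and has diameter at most $\theta r$. By Lemma 3.4,
$$N^*(Q')\le C_2N(x,r)\le C_3\Big(1+\frac N{\log(1/t)}\Big),$$
with $C_3$ independent of $t$. We choose $t$ with $\log(1/t)\ge4C_3$, and $N_0\ge4C_3$. ∎

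## 5. Balls without free boundary points

**Lemma 5.1.** *For every $M\ge1$ there is $\eta=\eta(M,L)>0$ with the following property. If*
$$0<H_1(x,R)\le ME(x,\theta R),$$
*then $B(x,R/4)$ contains a ball of radius $\eta R$ that does not meet $\Gamma$.*

*Proof.* Let $B=B(x,R)$ and $B'=\frac18B$. Dividing $w$ and $\psi$ by a constant, we may assume $H_1(x,R)=1$. By Lemma 2.2 and (2.4),
$$[w]_{C^s(\frac14B)}\le CR^s.$$
Let $\delta>0$ be small, depending on $M$. If $w\ge\delta R^{2s}$ at some point of $B'$, then $w>0$ in a ball of radius $c\delta^{1/s}R$ around that point, and we are done.

Otherwise $w<\delta R^{2s}$ in $B'$. Then $w$ contributes at most $C\delta$ to $E(x,\theta R)\ge1/M$. So, for small $\delta$, the mean of $g$ over $\theta B$ is at least $4m$, where $m=c/M$. By Lemma 2.2 there is $z\in\theta B$ with $\psi_{B'}(z)\ge4m$.

Lemma 3.1 gives $|\nabla\psi_{B'}|\le C/R$ in $\frac12B'$. Hence $\psi_{B'}\ge2m$ in a ball $B''=B(z,c'mR)\subset\frac12B'$. By (2.2),
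$$\psi_{B''}\ge2m-C\delta m^{-2s}\ge m\quad\text{in }\tfrac12B''$$
if $\delta$ is small. After decreasing $\delta$ once more, Lemma 2.3 shows that $w=0$ in $\frac14B''$. ∎

**Remark 5.2.** Section 2, inequality (3.2) and Lemma 5.1 use only (K1), the smoothness of $\psi$, and (K2) for $j\le1$. For any finite range of $j$, the bound (K2) holds for every operator with symbol in $S^{2s}_{1,0}$.

## 6. Proof of Theorem 1.1

### 6.1. Counting cubes

The following argument is a version of the one in [Ga, Section 6].

**Theorem 6.1.** *Let $L$ be admissible. There is $\epsilon_1(L)>0$ such that every solution of (2.1) satisfies $\dim_{\overline{\mathcal M}}(\Gamma\cap F)\le n-\epsilon_1$ for all compact $F\subset B_0$.*

*Proof.* By (4.1), it suffices to consider $\Gamma\cap Q_0$ with $N^*(Q_0)<\infty$. By Lemma 4.1, and by Lemma 5.1 with $M=e^{N_0}$, there is $J=J(L)$ such that for each dyadic $Q\subset Q_0$ we can mark one cube $Q'\in\mathcal D^J(Q)$ as follows:

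- if $N^*(Q)>N_0$, then $N^*(Q')\le N^*(Q)/2$;
- if $N^*(Q)\le N_0$, then $Q'\cap\Gamma=\varnothing$.

Each $Q_j\in\mathcal D^{jJ}(Q_0)$ ends a unique chain $Q_0\supset Q_1\supset\dots\supset Q_j$ with $Q_i\in\mathcal D^J(Q_{i-1})$. Give $Q_j$ the weight $2^{-p}$, where $p$ is the number of marked cubes in its chain. The weights of all cubes in $\mathcal D^{jJ}(Q_0)$ add up to $(2^{nJ}-\frac12)^j$.

If $Q_j$ meets $\Gamma$, then every marked cube in its chain is of the first kind. Therefore $2^p\le N^*(Q_0)$. It follows that
$$\#\{Q\in\mathcal D^{jJ}(Q_0):Q\cap\Gamma\ne\varnothing\}\le N^*(Q_0)\big(2^{nJ}-\tfrac12\big)^j.$$
The theorem holds with $\epsilon_1$ defined by $2^{(n-\epsilon_1)J}=2^{nJ}-\frac12$. ∎

### 6.2. Powers of the Laplacian on homogeneous kernels

If $h$ is holomorphic and bounded in $\{\xi\in\mathbb C^n:|\xi|<6\}$, then
$$\big\|h|_{\mathbb S^{n-1}}\big\|_*\le C(n)\sup|h|.\tag{6.1}$$
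Indeed, the Taylor term of degree $i$ is at most $6^{-i}\sup|h|$ on the sphere. Only terms with $i\ge\ell$ contribute to $h_\ell$, and the projection onto harmonics of degree $\ell$ has norm at most $C(1+\ell)^n$ on $L^\infty$.

For $\tau>0$, let
$$c_k(\tau)=\prod_{i=0}^{k-1}(n+\tau+2i)(2+\tau+2i).$$
Note that $(2k)!\le c_k(\tau)\le C(n,\tau)^k(2k)!$.

**Lemma 6.2.** *For smooth $a$ on $\mathbb S^{n-1}$, define $T_ka$ by*
$$\Delta^k\big(|z|^{-n-\tau}a(z/|z|)\big)=c_k(\tau)\,|z|^{-n-\tau-2k}\,(T_ka)(z/|z|).$$
*Then*
$$\|T_ka\|_\infty\le\sum_\ell e^{\pi(\ell+n)/2}\|a_\ell\|_\infty.$$
*If $\|a\|_*<\infty$, then $T_ka$ converges uniformly, as $k\to\infty$, to*
$$A_\tau a(e)=\frac{\int_{\mathbb S^{n-1}}(e\cdot\omega)_+^\tau\,a(\omega)\,d\omega}{\int_{\mathbb S^{n-1}}(e\cdot\omega)_+^\tau\,d\omega}.$$

*Proof.* In polar coordinates we find $T_ka_\ell=t_{k,\ell}\,a_\ell$, where
$$t_{k,\ell}=\prod_{i=0}^{k-1}\Big(1-\frac{\ell(\ell+n-2)}{(n+\tau+2i)(2+\tau+2i)}\Big).$$
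The product formula for $\sinh$ gives
$$|t_{k,\ell}|\le\prod_{i\ge1}\Big(1+\frac{(\ell+n)^2}{4i^2}\Big)\le e^{\pi(\ell+n)/2},$$
which proves the first claim.

For the second claim, we use the identity
$$\big(\Delta_{\mathbb S^{n-1}}+(\tau+2)(\tau+n)\big)(e\cdot\omega)_+^{\tau+2}=(\tau+2)(\tau+1)(e\cdot\omega)_+^\tau.$$
Integrating it against $a_\ell$ and against $1$ gives $A_\tau a_\ell=t_{1,\ell}A_{\tau+2}a_\ell$. By iteration,
$$A_\tau a_\ell=t_{k,\ell}\,A_{\tau+2k}a_\ell.$$
The operators $A_{\tau+2k}$ form an approximate identity, so $t_{k,\ell}a_\ell\to A_\tau a_\ell$ uniformly. Since $e^{\pi/2}<5$, dominated convergence allows us to sum over $\ell$. ∎

### 6.3. Stable operators are admissible

*Proof of Theorem 1.1.* Let $B_0\Subset\Omega$ have radius at most $1/2$. Set $w=(u-\varphi)\mathbf 1_{B_0}$ and $\psi=L(u-w)$.

Multiply the Schwartz kernel of $L$ by a fixed cutoff in $x-y$ that equals one for $|x-y|\le2$. The result is a translation invariant elliptic operator with symbol in $S^{2s}_{1,0}$. On functions supported in $\overline{B_0}$, it agrees with $L$ in $B_0$. So (2.1) holds with $g=Lu$.

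Condition (K1) is clear. Condition (K2) holds because exponential decay of $\|a_\ell\|_\infty$ makes $a$ analytic. Lemma 6.2 with $\tau=2s$ gives $T_ka\ge\frac12\min a$ for large $k$, which implies (K3). None of these constants depends on $B_0$.

It remains to check that $\psi$ is analytic. Given a compact subset of $B_0$ and $j\ge1$, take a cutoff $\chi\in C_c^\infty(B_0)$ that equals one on a fixed neighborhood of that set and satisfies $|\nabla^i\chi|\le(Cj)^i$ for $i\le j+2$. On the compact set, for $|\alpha|=j$,
$$\partial^\alpha\psi=L\,\partial^\alpha(\chi\varphi)-\int_{\mathbb R^n}\partial_x^\alpha K(\cdot,y)\,(1-\chi(y))\,(u-w)(y)\,dy,\tag{6.2}$$
where $K$ is the untruncated kernel. Both terms are bounded by $C^{j+1}j!$, with $C$ depending also on $u$, $\varphi$ and the compact set. Theorem 6.1 now applies. ∎

## 7. Proof of Theorem 1.4 and Corollary 1.5

When the principal symbol is isotropic, Lemma 5.1 can be replaced by a sharp covering. We use two facts about solutions $W$ of the thin obstacle problem for the Laplacian in $\mathbb R^{n+1}_+$ with zero obstacle. They are $C^1$ up to the boundary [Ca], and their free boundaries have Hausdorff dimension at most $n-1$ [FS1].

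**Proposition 7.1.** *Let $L$ be admissible and classical of order one. Assume that its principal symbol over $B_0$ is the norm $|\xi|_x$ of a smooth Riemannian metric. Then every solution of (2.1) satisfies $\dim_{\overline{\mathcal M}}(\Gamma\cap F)\le n-1$ for all compact $F\subset B_0$.*

*Proof.* Fix $Q_0$ with $N^*(Q_0)<\infty$, let $\Gamma_0=\Gamma\cap Q_0$, and fix $\alpha>n-1$.

**Claim.** *There is $J$ such that, for $x\in\Gamma_0$ and $r\le1/J$, the set $\Gamma_0\cap\overline B(x,r)$ is covered by balls centered in $\Gamma_0$ whose radii satisfy $r_l\ge r/J$ and $\sum_l r_l^\alpha\le r^\alpha/2$.*

Assume the Claim, and let $\delta>0$ be small. Start from a fixed finite cover of $\Gamma_0$, and apply the Claim repeatedly to every ball of radius larger than $\delta$. We obtain a cover with radii in $[\delta/J,\delta]$ and $\sum r_l^\alpha\le C$. It has at most $C(J/\delta)^\alpha$ balls. Hence $\dim_{\overline{\mathcal M}}\Gamma_0\le\alpha$, and the proposition follows from (4.1).

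*Proof of the Claim.* Suppose that it fails for each $J=i$, at $x_i$ and $r_i\le1/i$. We may assume $x_i\to x_\infty$. Let $R_i=r_i/\theta$, $B^i=B(x_i,R_i)$ and $h_i=H(x_i,R_i)$. On the unit ball $B_1$, define
$$w_i=\frac{w_{B^i}(x_i+R_i\,\cdot)}{R_ih_i},\qquad g_i=\frac{g(x_i+R_i\,\cdot)}{h_i},\qquad\psi_i=\frac{\psi_{B^i}(x_i+R_i\,\cdot)}{h_i}.$$
By the definition of $H$, Lemma 2.2 and (2.4), we may pass to a subsequence such that:

- $w_i\to w_\infty$ weakly as measures on $\overline{B_1}$, and uniformly on $B_{1/4}$;
- $\psi_i\to\psi_\infty$ uniformly on $B_{1/2}$, with $\psi_\infty$ analytic;
- $g_i\to g_\infty$ weakly-$*$ in $L^\infty(B_{1/2})$.

Since $N(x_i,R_i)\le N^*(Q_0)$, we have $\int_{B_\theta}(w_\infty+g_\infty)>0$.

The adjoints of the rescaled operators have symbols $|\xi|_{x_i+R_ix}+O(R_i)$ for $x\in\overline{B_1}$. Therefore, in $B_{1/4}$,
$$g_\infty=|D|_{x_\infty}w_\infty+\psi_\infty\ge0,\qquad g_\infty=0\ \text{ in }\{w_\infty>0\}.$$
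Work with the constant metric at $x_\infty$. Let $W$ be the sum of the Poisson extension of $w_\infty$ and of the harmonic function $W_0$ with $W_0=0$ and $-\partial_tW_0=\psi_\infty$ on $\{t=0\}$. The latter exists near $\overline{B_{1/4}}$ by the Cauchy–Kovalevskaya theorem. Then $W$ is a nonzero solution of the thin obstacle problem in a connected one-sided neighborhood of $B_{1/4}$. Its boundary values are $W=w_\infty$ and $-\partial_tW=g_\infty$. In particular, $g_\infty$ is continuous.

In the interior of $\{w_\infty=0\}$, the function $g_\infty$ is analytic. By uniqueness for the Cauchy problem, it does not vanish identically on any component of that interior. Together with [FS1], this shows that the compact set
$$Z=\{w_\infty=g_\infty=0\}\cap\overline{B_\theta}$$
has Hausdorff dimension at most $n-1$.

Next we show that each $z\in\overline{B_\theta}\setminus Z$ has a neighborhood that misses the rescaled free boundaries for large $i$. If $w_\infty(z)>0$, this follows from uniform convergence. If $g_\infty(z)>0$, take a small ball $B'$ centered at $z$ on which $g_\infty\ge2m>0$, and hence $w_\infty=0$. Then $w_i\to0$ uniformly on $B'$, so $(\psi_i)_{B'}\to g_\infty$ as distributions. By Lemma 3.1 these functions are bounded in $C^1(\frac12B')$, so the convergence is uniform there. Lemma 2.3 gives $w_i=0$ in $\frac14B'$ for large $i$.

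Cover $Z$ by finitely many open balls with radii satisfying $\sum(2\rho_l)^\alpha\le\theta^\alpha/2$. For large $i$, they cover the part of the rescaled free boundary in $\overline{B_\theta}$. Scale back, discard the balls that miss $\Gamma_0$, and recenter the others in $\Gamma_0$ with doubled radii. This contradicts the choice of $x_i$ and $r_i$. ∎

*Proof of Theorem 1.4.* Combine Proposition 7.1, for $n=d-1$, with Lemma A.1. ∎

*Proof of Corollary 1.5.* Both problems are locally of the form (2.1). In a cube $Q_0$ as in (4.1), Lemma 3.1 gives, for small $r$,
$$E(x,2r)\le CH(x,r/\theta)\le Ce^{N^*(Q_0)}E(x,r).$$
This is the doubling inequality.

Suppose now that $w$ and $g$ vanish to infinite order at $x$. Take $R$ with $H(x,R)<\infty$. By Lemma 3.4 we must have $E(x,\theta R)=0$. Since $R$ can be chosen locally uniformly in $x$, the set of such points is open and closed. ∎

## 8. Proof of Theorem 1.3 (1)

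Let $T_k$ be as in Lemma 6.2, with $\tau=2s$. Let $\mathcal U_k$ be the set of densities with $1/k<T_ka<k$ on the sphere. It is open in $C^\infty$. By Lemma 6.2, every positive even polynomial belongs to $\mathcal U_k$ for all large $k$. Hence the densities that belong to infinitely many $\mathcal U_k$ form a dense $G_\delta$ set.

Fix such a density, and define $w$ and $\psi$ as in Section 6.3. Remark 5.2 applies. Let $0\in\Gamma$. By the Lebesgue density theorem, it suffices to show that $0$ is not a density point of $\Gamma$. The constants below may depend on the solution and on the point.

We first show that $E(0,\rho)$ does not vanish to infinite order. Suppose that it does, and take $k$ with $a\in\mathcal U_k$. Formula (6.2), with $\Delta^k$ in place of $\partial^\alpha$, gives $|\Delta^k\psi(0)|\le C^k(2k)!$. Write (3.3) with $B_0$ and $\psi$ in place of $B_R$ and $\psi_R$, and let $\rho\to0$. The term containing $\psi_\rho$ tends to zero by (3.2). Fatou's lemma gives
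$$\int_{B_0}w(y)|y|^{-n-2s-2k}\,dy\le kC^k.$$
As this holds for infinitely many $k$, the function $w$ vanishes near $0$. This contradicts $0\in\Gamma$.

Thus $\rho^{-p}E(0,\rho)$ is unbounded as $\rho\to0$, for some integer $p\ge1$. Fix a small $R_0$. We can choose $r_i\to0$ such that $E_i:=E(0,r_i)\ge r_i^p$ and
$$E(0,t)\le(t/r_i)^pE_i\qquad\text{for }r_i\le t\le R_0.$$
Let $R=r_i/\theta$. Summing over dyadic annuli, we find in $B_{R/2}$ that
$$|\nabla^{p+1}\psi_{B_R}|\le C+C\int_{B_0\setminus B_R}\frac{w(y)\,dy}{|y|^{n+2s+p+1}}\le CR^{-p-1}E_i.$$
We also have $E(0,R)\le CE_i$. As in Step 3 of Proposition 3.2, inequality (3.2) then bounds the Taylor polynomial of degree $p$ of $\psi_{B_R}(R\,\cdot)$ by $CE_i$. Therefore
$$H_1(0,R)\le CE(0,\theta R),$$
with $C$ independent of $i$. By Lemma 5.1, a fixed proportion of each ball $B_{r_i/\theta}$ misses $\Gamma$. ∎

## 9. Example of a smooth density with $|\Gamma|>0$

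*Proof of Theorem 1.3 (2).* Let $Z\subset\mathbb S^{n-1}$ be closed, symmetric, nowhere dense and of positive measure. Let $h\ge0$ be a smooth even function on the sphere with zero set $Z$. Set
$$\varphi(x)=|x|^{2s-n},\qquad u(x)=|x|^{2s-n}\big(1+\epsilon h(x/|x|)\big).$$
The Fourier transform $\hat u$ is even, homogeneous of degree $-2s$, and smooth away from $0$. On the sphere, it converges in $C^\infty$ to a positive constant as $\epsilon\to0$.

For small $\epsilon$, the inverse Fourier transform of $1/\hat u$ is therefore an even homogeneous distribution of degree $-n-2s$. Away from $0$ it equals $-a(y/|y|)|y|^{-n-2s}$, with $a$ close in $C^\infty$ to a positive constant. No nonzero even distribution of this degree is supported at $0$. So $1/\hat u$ is the symbol of the operator (1.1) with density $a$ and $b=0$.

Consequently $Lu=\delta_0$, and $u$ solves (1.2) in $\Omega=\mathbb R^n\setminus\{0\}$ with the analytic obstacle $\varphi$. Its free boundary is the cone over $Z$. ∎

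## Appendix A. The boundary operator of the Signorini problem

We use the classical analytic pseudodifferential operators of L. Boutet de Monvel and P. Krée [BK, Bo]. The facts that we need are the following. All of them are local.

**(P1)** These operators have kernels that are analytic off the diagonal, and they preserve local analyticity. Modulo operators with analytic kernels, the class is closed under composition, adjoints, and parametrices of elliptic elements, with the usual symbolic calculus. It contains the boundary layer potentials of a constant coefficient elliptic system on an analytic hypersurface.

**(P2)** Let such an operator have order one and right symbol $\sum_jp_j(y,\xi)$, with $p_j$ homogeneous of degree $1-j$. Then $|p_j|\le C^{j+1}j!$ for $|\xi|=1$. Near the diagonal, its kernel is an analytic function plus $\sum_jG_j(y,x-y)$. Here $G_j(y,\cdot)$ has Fourier transform $p_j(y,\cdot)$ away from $0$. It is homogeneous of degree $j-n-1$, up to a polynomial of that degree times $\log|z|$ when $j\ge n+1$. Moreover,
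$$|\nabla_z^iG_j(y,z)|\le C^{i+j+1}\,i!\,|z|^{j-n-1-i}\big(1+|\log|z||\big),\tag{A.1}$$
and the logarithm is absent for $j\le n$.

**Lemma A.1.** *In the setting of Theorem 1.4, every point of $\Sigma$ has an analytic chart containing a ball $B_0$ around it, in which $w=(\varphi-U\cdot\nu)\mathbf 1_{B_0}$ and the pressure $g$ satisfy (2.1). The function $\psi$ is analytic. The operator $L$ is admissible and classical of order one, with principal symbol $\kappa|\xi|_x$ over $B_0$, where $\kappa>0$ is constant and $|\cdot|_x$ is the metric of $\Sigma$.*

*Proof.* We take a chart in which the given point is $0$ and the metric at $0$ is Euclidean. Vectors are written in an analytic orthonormal frame adapted to $\Sigma$.

*Step 1: reduction to the boundary.* This step is the analytic counterpart of the reduction in [Sc]. By the Cauchy–Kovalevskaya theorem, there is a local analytic solution $U_0$ of $\operatorname{div}\sigma(U_0)+f=0$ with $U_0=\varphi\nu$ and $\sigma(U_0)\nu=0$ on $\Sigma$. Subtracting it, we may assume $f=0$ and $\varphi=0$.

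Apply Somigliana's representation formula to a cutoff of $U$, and take the trace on $\Sigma$. Near $0$, and modulo analytic functions, we obtain
$$\mathcal S(\sigma(U)\nu)=(\tfrac12+\mathcal K)U,$$
where $\mathcal S$ and $\mathcal K$ are the single and double layer operators. The operator $\mathcal S$ is elliptic of order $-1$. Hence $\sigma(U)\nu=\mathcal PU$ modulo analytic functions, with $\mathcal P=\mathcal S^{-1}(\frac12+\mathcal K)$.

The principal symbol of $\mathcal P$ is the Dirichlet-to-Neumann symbol of a half-space. It is positive definite because the elastic energy is positive. Split $\mathcal P$ into tangential and normal blocks. The tangential traction vanishes, so we can eliminate the tangential displacement. This gives $g=Lw$ modulo analytic functions, where
$$L=\mathcal P_{\nu\nu}-\mathcal P_{\nu T}\mathcal P_{TT}^{-1}\mathcal P_{T\nu}.$$
We may take $L$ real. Its principal symbol is positive and rotation invariant, so it equals $\kappa|\xi|_x$.

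Cutting $w$ off at $\partial B_0$ changes $Lw$ by a function analytic in $B_0$. Gluing $L$ to $(1-\Delta)^{1/2}$ away from $\overline{B_0}$ makes it globally elliptic. It remains to verify (K1)–(K3) when $B_0$ is small.

*Step 2: the form of the symbol.* Call a classical symbol of order $q$ *tame* if its $j$-th term is
$$|\xi|_y^{q-j}P_j(y,\xi/|\xi|_y),$$
where $P_j(y,\cdot)$ is a polynomial of degree at most $D(j+1)$ with smooth coefficients, for some fixed $D$.

The symbols of $\mathcal S$ and $\mathcal K$ are tame. Indeed, let $X$ parametrize $\Sigma$ and put $z=x-y$. Their kernels are finite sums of analytic functions times powers of $|X(x)-X(y)|$, and
$$|X(x)-X(y)|^2=|z|_y^2+O(|z|^3).$$
By the binomial series, the $j$-th homogeneous term of each kernel is a power of $|z|_y$ times a polynomial of degree $O(j+1)$ in $z/|z|_y$. The Fourier transform preserves the degree of spherical harmonics.

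The principal symbols of $\mathcal S$ and $\mathcal P_{TT}$, and their inverses, are equivariant under the orthogonal group of the tangent space. Their entries are therefore polynomials of degree at most two on the unit cosphere.

A derivative in $\xi$ or $y$ raises the degree of $P_j$ by at most two. So the composition and adjoint formulas preserve tameness. The recursion for the parametrices of $\mathcal S$ and $\mathcal P_{TT}$ does too, by induction on $j$, with $D$ replaced by $2D+6$. Thus $L$ is tame.

Let $p_j$ be the terms of its right symbol. Replace $P_j$ by its harmonic extension from the unit cosphere. By (P2) and the bound on its degree, it is at most $C^{j+1}j!$ on any fixed complex ball. On the Euclidean unit sphere we have $|\xi|_y^2=1+q_y(\xi)$, where the quadratic form $q_y$ tends to zero as $y\to0$. For small $y$, the restriction of $p_j(y,\cdot)$ to that sphere therefore extends holomorphically to $\{|\xi|<6\}$, with bound $C^{j+1}j!$. By (6.1),
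$$\|p_j(y,\cdot)\|_*\le C^{j+1}j!,\qquad\|p_0(y,\cdot)-\kappa\|_*\to0\ \text{ as }y\to0.\tag{A.2}$$

*Step 3: the kernel.* The term $-G_0$ is a positive multiple of $|z|_y^{-n-1}$. Thus (K1) and (K2) follow from (A.1) when $B_0$ is small.

For (K3), fix $k\ge1$ and set
$$\Theta_k(z)=c_k(1)\,|z|^{-n-1-2k}.$$
Consider first $j\le k$. Put $h=\lceil j/2\rceil$ and $\tau=1-j+2h\in\{1,2\}$. Away from $z=0$,
$$\Delta^kG_j=(-1)^h\Delta^{k-h}\mathcal F^{-1}\big(|\xi|^{2h}p_j\big),$$
and $|\xi|^{2h}p_j$ is homogeneous of degree $\tau$. For a spherical harmonic $Y_\ell$ of degree $\ell$, Bochner's formula gives
$$\mathcal F^{-1}(|\xi|^\tau Y_\ell)=\gamma_\ell\,|z|^{-n-\tau}Y_\ell\quad(z\ne0),\qquad|\gamma_\ell|\le C(1+\ell)^{n+2}.$$

From the definition of $c_k$ we have $c_{k-h}(1)\le c_k(1)/(2h)!$ and $c_{k-h}(2)\le c_{k-h+1}(1)$. For both parities of $j$, this yields $c_{k-h}(\tau)\le2^jc_k(1)/j!$. Since $(1+\ell)^{n+2}e^{\pi\ell/2}\le C5^\ell$, Lemma 6.2 and (A.2) give
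$$|\Delta^kG_j|\le C\,\frac{2^j}{j!}\,\|p_j\|_*\,|z|^j\,\Theta_k\le C(C|z|)^j\,\Theta_k.$$
The same estimate, applied to $p_0-\kappa|\xi|$, shows that
$$-\Delta^kG_0=(\kappa'+o(1))\,\Theta_k\quad\text{as }y\to0,$$
uniformly in $k$, with $\kappa'>0$.

For $j>k$, (A.1) gives directly
$$|\Delta^kG_j|\le(C|z|)^j\big(1+|\log|z||\big)\,\Theta_k.$$
The analytic remainder in (P2) contributes at most $C^k(2k)!\le(C|z|^2)^k\,\Theta_k$.

Summing these bounds, we conclude that $\Delta_x^kK\ge\frac12\kappa'\,\Theta_k$ for all $k\ge1$, once $B_0$ is small enough. This is (K3). ∎
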